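# The Hilbert scheme of points in three-space is not reduced

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\operatorname{Hilb}^n(\mathbb A^3)$ is non-reduced for all sufficiently large $n$, over every field. Consequently the scheme of commuting triples of large matrices is non-reduced, and so are certain explicit Gröbner strata in three variables. The nilpotent function we construct is the discriminant of a surface containing the universal subscheme.

## 1. Background and results

Lederer [Le] determines the components of the part of a lexicographic Gröbner stratum that parametrizes distinct points. He then uses Iarrobino's dimension count to show that this description fails for the whole stratum. The underlying problem is to understand the Hilbert scheme beyond the locus of distinct points. A basic question there, going back to Fogarty [Fo], is whether the Hilbert scheme is reduced.

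The best previous results I know are the following.

* The Hilbert scheme of points on a smooth surface is smooth (Fogarty [Fo]).
* $\operatorname{Hilb}^n(\mathbb A^3)$ is reducible for large $n$, in fact for $n\ge78$ (Iarrobino [I1, I2]).
* Non-reducedness was first proved for $\mathbb A^{16}$ by Jelisiejew [J1]. Szachniewicz proved it for $\operatorname{Hilb}^{13}(\mathbb A^6)$ [Sz], and Jelisiejew for $\operatorname{Hilb}^{21}(\mathbb A^4)$ [J2].
* Schemes of four or more commuting matrices can be non-reduced (Jelisiejew–Šivic [JŠ]).
* For $\mathbb A^3$, the parity conjecture for tangent spaces and the constancy of the Behrend function have been disproved [GGGL, JKS]. Neither result produces a nilpotent.

Reducedness in dimension three, the remaining case, is posed as an open problem in [J3]. To my knowledge it has stayed open. The literature is cited from memory.

**Theorem.** *Over every field $k$, the scheme $\operatorname{Hilb}^n(\mathbb A^3_k)$ is non-reduced for all $n\ge 3\cdot10^{11}$.*

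*More precisely, let $k$ be algebraically closed, $\nu\ge1$, and $n\ge3\cdot10^{11}\nu^2$. Then some local ring of $\operatorname{Hilb}^n(\mathbb A^3_k)$ contains a nilpotent $g$ with $g^\nu\neq0$.*

**Corollary.** *Let $k$ be algebraically closed.*

1. *For a smooth quasi-projective variety $X$, the schemes $\operatorname{Hilb}^n(X)$ are reduced for all $n$ if and only if $\dim X\le2$.*
2. *For $n\ge3\cdot10^{11}$, the entries of the commutators of three generic $n\times n$ matrices generate a non-radical ideal.*
3. *For all large $d$, the Hilbert scheme of $\mathbb A^3$ is non-reduced at $(x,y,z)^d$. The border basis scheme of this ideal is non-reduced, as is its Gröbner stratum for every degree-compatible term order.*

**Idea of the proof.** A finite subscheme of a smooth surface is smoothable. So if a non-smoothable scheme $Z$ lies on a surface $F=0$, the surface must stay singular when the pair is deformed. Its discriminant is therefore nilpotent. We show that it is nonzero by constructing a deformation over an Artin ring.

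The main step is Proposition 4. Let $M$ be a module of bounded Loewy length but *arbitrarily large dimension*. After adding a *bounded* number of copies of $k$, it follows a smoothing of $F$ to a prescribed order, over a suitable Artin base. A determinantal construction turns this deformation of modules into a deformation of ideals. Because the number of added copies is bounded, the resulting family of ideals is still too large to be smoothable.

**Credits for ideas.** The dimension count is Iarrobino's, carried out on a singular surface as in Miró-Roig–Pons-Llopis [MP]. The linear functional in Lemma 3 is a "design" for the pigeonhole principle, a device from proof complexity [BCEIP, Ra]. Section 6 uses the classical deformation theory of Hilbert–Burch matrices.

## 2. Notation and cited facts

Unless stated otherwise, $k$ is algebraically closed. Put $S=k[x,y,z]$, $\mathfrak m=(x,y,z)$ and $H_n=\operatorname{Hilb}^n(\mathbb A^3_k)$. As an $S$-module, $k$ means $S/\mathfrak m$. The *smoothable locus* $H_n^{\rm sm}$ is the closure of the locus of $n$ distinct points; it has dimension $3n$. An *Artin ring* is a finite-dimensional local commutative $k$-algebra.

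Besides standard commutative algebra, we use three facts.

* **(A)** [Fo] Over an algebraically closed field, every finite subscheme of a smooth quasi-projective surface is a limit of reduced subschemes.
* **(B)** (Chevalley; see [Ma, §32].) The completion of a reduced local ring essentially of finite type over a field is reduced.
* **(C)** [BLVŽ] Write $[t]=\{1,\dots,t\}$. A *matching* is a subset of $[t]\times[h]$ with no two elements in the same row or column. The simplicial complex $\Delta_{t,h}$ of matchings is $(t-2)$-connected if $h\ge2t-1$. In particular $\widetilde H_{t-2}(\Delta_{t,h};k)=0$.

Fix $\nu\ge1$, and set
$$
(e,f)=\begin{cases}(8,9)&\text{if }\operatorname{char}k=2,\\ (9,9)&\text{if }\operatorname{char}k=7,\\ (8,8)&\text{otherwise.}\end{cases}
$$
Thus $f\ge e\ge8$, and both $e-1$ and $f$ are nonzero in $k$. Put
$$
F=x^e+y^f+z^f,\qquad \kappa=e(f-1)^2,\qquad j=3e\kappa\nu,\qquad h=2j .
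$$

**Lemma 1.** *Let $\mathcal O$ be the local ring at a closed point of a $k$-scheme of finite type. If $\Lambda=\widehat{\mathcal O}[[w_1,\dots,w_t]]$ contains a nilpotent $\delta$ with $\delta^\nu\ne0$, then $\mathcal O$ contains a nilpotent $g$ with $g^\nu\ne0$.*

*Proof.* Let $g_1,\dots,g_s$ generate the nilradical of $\mathcal O$. By (B), $\Lambda/(g_1,\dots,g_s)$ is reduced, so $\delta=\sum a_ig_i$ with $a_i\in\Lambda$. Hence the polynomial $(\sum T_ig_i)^\nu\in\mathcal O[T_1,\dots,T_s]$ is nonzero. Since $k$ is infinite, it takes a nonzero value on $k^s$. ∎

## 3. A nilpotent function

**Proposition 2.** *Let $I\subset S$ be an $\mathfrak m$-primary ideal of colength $n$, with $F\in I$ and $[I]\notin H_n^{\rm sm}$. Suppose there are an Artin ring $R$, an element $\tau\in\mathfrak m_R$, and a flat deformation $R[x,y,z]/I_R$ of $S/I$ such that*
$$F+\tau x\in I_R,\qquad \tau^{\kappa\nu}\neq0 .$$
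*Then $\mathcal O=\mathcal O_{H_n,[I]}$ contains a nilpotent $g$ with $g^\nu\ne0$.*

*Proof.* The deformation gives a local homomorphism $\widehat{\mathcal O}\to R$. Extend it to a surjection
$$\Lambda=\widehat{\mathcal O}[[w_1,\dots,w_t]]\twoheadrightarrow R .$$
Let $\mathfrak n$ be the maximal ideal of $\Lambda$. Let $\mathcal A=\Lambda[x,y,z]/\mathcal I$ be the pullback of the universal algebra; it is free of rank $n$ over $\Lambda$. The ideal $\mathcal I$ maps onto $I_R$, so we can choose $G\in\mathcal I$ lifting $F+\tau x$. With subscripts denoting partial derivatives, put
$$C=\Lambda[[x,y,z]]/(G,G_y,G_z).$$
Modulo $\mathfrak n$, these three equations form a regular sequence generating $(x^e,y^{f-1},z^{f-1})$. So $C$ is finite and flat over $\Lambda$ [Ma, Theorem 8.4 and Corollary to Theorem 22.5], hence free. Define
$$\delta=\det\big(G_x\colon C\to C\big)\in\Lambda .$$

*Step 1: $\delta^\nu\neq0$.* We have
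$$C\otimes_\Lambda R=R[x,y,z]/(x^e+\tau x,\,y^{f-1},\,z^{f-1}),$$
and $G_x$ maps to $\tau+ex^{e-1}$. On $R[x]/(x^e+\tau x)$, multiplication by this element sends
$$1\mapsto\tau+ex^{e-1},\qquad x^i\mapsto(1-e)\tau x^i\quad(1\le i<e).$$
Therefore $\delta$ maps to $\big((1-e)^{e-1}\tau^e\big)^{(f-1)^2}$, a unit times $\tau^\kappa$. Its $\nu$-th power is nonzero.

*Step 2: $\delta$ is nilpotent.* The variables are nilpotent in $\mathcal A/\mathfrak n\mathcal A$, and $\mathcal A$ is $\mathfrak n$-adically complete. So $\Lambda[x,y,z]\to\mathcal A$ extends to $\Lambda[[x,y,z]]$, and $\mathcal A/(G_y,G_z)$ is a quotient of $C$. By Cayley–Hamilton, $\delta\in G_xC$. Hence
$$\delta\in(G_x,G_y,G_z)\,\mathcal A. \tag{1}$$

Suppose some prime $\mathfrak p\subset\Lambda$ does not contain $\delta$, and let $K$ be an algebraic closure of its residue field. The scheme $\operatorname{Spec}(\mathcal A\otimes_\Lambda K)$ lies on the surface $\{G=0\}\subset\mathbb A^3_K$. By (1), it lies in the smooth locus of this surface, so it is smoothable by (A). Thus $\mathfrak p$ maps into the closed set $H_n^{\rm sm}$. The same then holds for its specialization $\mathfrak n$, contradicting $[I]\notin H_n^{\rm sm}$.

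So $\delta$ lies in every prime of $\Lambda$. Now apply Lemma 1. ∎

## 4. Factoring a large scalar matrix through a small free module

In the next lemma, it is essential that $h=2j$ does not depend on $m$.

**Lemma 3.** *For every $m\ge1$ there are an Artin ring $R$, an element $\lambda\in\mathfrak m_R$, and an $m\times h$ matrix $U$ with entries in $\mathfrak m_R$ such that*
$$UU^{\mathsf T}=\lambda\cdot\mathrm{Id}_m,\qquad\lambda^j\neq0 .$$

*Proof. Step 1: compatible combinations of words.* Let $W_t$ be the $k$-vector space with basis the words of length $t$ in the alphabet $[h]$ that have no repeated letter. Let $\partial_p\colon W_t\to W_{t-1}$ delete the $p$-th letter. We construct $\mu_t\in W_t$ for $0\le t\le j$ such that $\mu_0$ is the empty word and
$$\partial_p\mu_t=\mu_{t-1}\qquad(1\le p\le t). \tag{2}$$

Let $\mu_1$ be any one-letter word, and proceed by induction for $t\ge2$. Orient the faces of $\Delta_{t,h}$ by increasing row. Place the letters of each word of $\mu_{t-1}$, in order, in the rows $[t]\setminus\{p\}$. This gives a $(t-2)$-chain $c_p$.

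The chain $c=\sum_p(-1)^{p-1}c_p$ is a cycle. Indeed, for $p<p'$, the part of its boundary supported on the rows $[t]\setminus\{p,p'\}$ is
$$\big((-1)^{(p-1)+(p'-2)}+(-1)^{(p'-1)+(p-1)}\big)\mu_{t-2}=0 .$$
By (C), $c$ is the boundary of a $(t-1)$-chain, that is, of some $\mu_t\in W_t$. Comparing the parts supported on the rows $[t]\setminus\{p\}$ gives (2).

*Step 2: a function on sets.* For $\Gamma\subset[m]\times[h]$ with $|\Gamma|\le j$, define $\mu(\Gamma)\in k$ as follows. If $\Gamma$ is not a matching, put $\mu(\Gamma)=0$. If $\Gamma=\{(i_1,a_1),\dots,(i_t,a_t)\}$ is a matching with $i_1<\dots<i_t$, let $\mu(\Gamma)$ be the coefficient of the word $a_1\cdots a_t$ in $\mu_t$. Then $\mu(\varnothing)=1$, and
$$\sum_{a=1}^h\mu\big(\Gamma\cup\{(i,a)\}\big)=\mu(\Gamma)\qquad(|\Gamma|<j,\ i\in[m]). \tag{3}$$
If $\Gamma$ is not a matching, both sides vanish. If $\Gamma$ is a matching containing some $(i,a_0)$, only the term $a=a_0$ contributes. In the remaining case, (3) follows from (2).

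*Step 3: the ring.* Grade $k[\lambda,u_{ia}: i\in[m],\,a\in[h]]$ by $\deg u_{ia}=1$ and $\deg\lambda=2$. Let $R$ be its quotient by all forms of degree greater than $2j$ and by
$$u_{ia}u_{i'a}\quad(i\ne i',\ a\in[h]),\qquad \sum_au_{ia}^2-\lambda\quad(i\in[m]). \tag{4}$$
Then $U=(u_{ia})$ satisfies $UU^{\mathsf T}=\lambda\,\mathrm{Id}_m$.

Define a linear functional $\theta$ on forms of degree $2j$ by
$$
\theta\Big(\lambda^b\prod u_{ia}^{n_{ia}}\Big)=
\begin{cases}\mu(\{(i,a):n_{ia}>0\})&\text{if all }n_{ia}\text{ are even},\\0&\text{otherwise.}\end{cases}
$$
It kills each monomial divisible by $u_{ia}u_{i'a}$ with $i\ne i'$, since the support of such a monomial is not a matching. It also kills the product of $\sum_au_{ia}^2-\lambda$ with any monomial of degree $2j-2$. If some $u$-exponent of that monomial is odd, every term is killed; otherwise this is (3).

So $\theta$ vanishes on the degree $2j$ part of the ideal generated by (4). Since $\theta(\lambda^j)=1$, we have $\lambda^j\ne0$ in $R$. ∎

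## 5. Deforming modules

**Proposition 4.** *Let $M$ be any finite-dimensional $S$-module killed by $(x^e,y^e,z^e)$. There are an Artin ring $R$, an element $\tau\in\mathfrak m_R$ with $\tau^{\kappa\nu}\neq0$, and a module $N_R$ over $R[x,y,z]/(F+\tau x)$, finite free over $R$, such that*
$$N_R\otimes_Rk\cong M\oplus k^h\quad\text{as $S$-modules}.$$

*Proof. Step 1: a deformation over $k[\lambda]$, with many copies of $k$ added.* Let $B=S/(x^e,y^e,z^e)$. Choose a surjection $P=B^{\oplus t}\to M$ with nonzero kernel $L$. Put $\ell=\dim M$ and $m=\dim L$. Using monomial bases, identify
$$\Big(k[\lambda,x,y,z]/(x^e+\lambda^{3e}x,\,y^e,\,z^e)\Big)^{\oplus t}$$
with $P\otimes_k k[\lambda]$ as a $k[\lambda]$-module. The variables act by commuting operators $X,Y,Z$, which agree modulo $\lambda^{3e}$ with their actions on $P$. Since $f\ge e$,
$$F(X,Y,Z)+\lambda^{3e}X=0. \tag{5}$$

Choose a weighted basis of $P$ as follows. The first $\ell$ vectors lift a basis of $M$ and have weight $0$. For each $i\geq0$, take vectors of $\mathfrak m^iL$ lifting a basis of $\mathfrak m^iL/\mathfrak m^{i+1}L$, and give them weight $i+1$. Since $\mathfrak m^{3e-2}B=0$, all weights $w_\alpha$ lie between $0$ and $3e-2$.

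In this basis write $X=X^0+\lambda^{3e}X^1$, where $X^0$ is the matrix of $x$ on $P$. The entry $X^0_{\alpha\beta}$ can be nonzero only if $w_\alpha>w_\beta$ or $w_\alpha=w_\beta=0$. Conjugation by $\operatorname{diag}(\lambda^{w_\alpha})$ replaces $X$ by the matrix $X'$ with entries
$$X'_{\alpha\beta}=\lambda^{w_\alpha-w_\beta}X^0_{\alpha\beta}+\lambda^{3e+w_\alpha-w_\beta}X^1_{\alpha\beta}.$$
These entries lie in $k[\lambda]$, and
$$X'\equiv\begin{pmatrix}x_M&0\\0&0\end{pmatrix}\pmod\lambda, \tag{6}$$
where $x_M$ is the matrix of $x$ on $M$. The same conjugation gives $Y',Z'$ with the analogous properties. The matrices $X',Y',Z'$ commute and satisfy (5).

*Step 2: replacing $m$ by $h$.* Take $R$ and $U$ from Lemma 3, and regard $R$ as a $k[\lambda]$-algebra. Let $\mathcal T$ be the non-unital $k[\lambda]$-algebra of block matrices, with diagonal blocks of sizes $\ell$ and $m$, of the form
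$$\begin{pmatrix}a&\lambda b\\c&\lambda d\end{pmatrix},$$
where $a,b,c,d$ have entries in $k[\lambda]$. The matrices $a,b,c,d$ are uniquely determined, so we can define a $k[\lambda]$-linear map
$$
\Theta\colon\mathcal T\to\operatorname{Mat}_{\ell+h}(R),\qquad
\begin{pmatrix}a&\lambda b\\c&\lambda d\end{pmatrix}\mapsto
\begin{pmatrix}a&bU\\U^{\mathsf T}c&U^{\mathsf T}dU\end{pmatrix}.
$$
This map is multiplicative. Indeed, since $UU^{\mathsf T}=\lambda\,\mathrm{Id}_m$, the image of a product and the product of the images both equal
$$
\begin{pmatrix}aa'+\lambda bc'&(ab'+\lambda bd')U\\
U^{\mathsf T}(ca'+\lambda dc')&U^{\mathsf T}(cb'+\lambda dd')U\end{pmatrix}.
$$

By (6), $X',Y',Z'$ lie in $\mathcal T$, and their images under $\Theta$ commute. The polynomial $F+\lambda^{3e}x$ has no constant term, so the images also satisfy (5). They make $N_R=R^{\ell+h}$ a module over $R[x,y,z]/(F+\tau x)$, where $\tau=\lambda^{3e}$.

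Since $U\equiv0$ modulo $\mathfrak m_R$, (6) shows that the closed fibre is $M\oplus k^h$. Finally, $\tau^{\kappa\nu}=\lambda^j\neq0$. ∎

## 6. From modules to ideals

Put $O=S/(F)$. It is free of rank $e$ over $k[y,z]$. Given integers $0=c_0<c_1<\dots<c_{q-1}$ with $q\ge2$, let
$$J=(g_0,\dots,g_{q-1})\subset O,\qquad g_i=y^{q-1-i}z^{c_i}.$$
Tensoring the standard resolution of this monomial ideal of $k[y,z]$ with $O$ gives an exact sequence
$$0\to O^{q-1}\xrightarrow{\ \Phi\ }O^q\xrightarrow{\ (g_i)\ }O\to O/J\to0. \tag{7}$$
The columns of the bidiagonal matrix $\Phi$ express the relations
$$z^{c_{i+1}-c_i}g_i=y\,g_{i+1}\qquad(0\le i\le q-2), \tag{8}$$
and the $g_i$ are its signed maximal minors. The quotient $O/J$ is supported at the origin, and $\dim_kO/J=e\sum c_i$.

**Lemma 5.** *Let $\pi\colon J\to N$ be a surjection onto a finite-dimensional $O$-module. Let $R$ be an Artin ring, $\tau\in\mathfrak m_R$, and $O_R=R[x,y,z]/(F+\tau x)$. If $N$ lifts to an $R$-flat $O_R$-module $N_R$, then $O/\ker\pi$ lifts to an $R$-flat quotient algebra of $O_R$.*

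*Proof.* The algebra $O_R$ is free over $R$, since its equation is monic in $x$. Lift the composite $O^q\to J\to N$ to a map $O_R^q\to N_R$. This map is surjective because $\mathfrak m_R$ is nilpotent. Since $N_R$ is flat, its kernel surjects onto the kernel of $O^q\to N$. So $\Phi$ lifts to a matrix $\Phi_R$ whose columns map to zero in $N_R$.

The signed maximal minors of $\Phi_R$ give a complex of flat $R$-modules
$$\mathcal K\colon\quad0\to O_R^{q-1}\xrightarrow{\Phi_R}O_R^q\to O_R .$$
By (7), $\mathcal K\otimes_Rk$ has no homology in positive degrees. By induction on length, the same holds for $\mathcal K\otimes_RE$ for every finite $R$-module $E$. Let $J_R$ be the ideal of maximal minors. Taking $E=R$ shows that $\mathcal K$ is an $R$-flat resolution of $O_R/J_R$, and that $J_R\cong\operatorname{coker}\Phi_R$. Taking general $E$ then shows that $O_R/J_R$ is flat.

In particular $J_R\otimes_Rk=J$, and $O_R^q\to N_R$ induces a surjection $\pi_R\colon J_R\to N_R$ lifting $\pi$. The exact sequence
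$$0\to N_R\to O_R/\ker\pi_R\to O_R/J_R\to0$$
shows that its middle term is flat. Since $N_R$ is flat, $\ker\pi_R$ surjects onto $\ker\pi$. So the closed fibre of the middle term is $O/\ker\pi$. ∎

## 7. Proof of the Theorem

**A family of ideals.** Put $r=7h$ and $q=r+h=8h$. Define $J\subset O$ as in Section 6, with
$$c_i=i\quad(0\le i<r),\qquad c_i=i+e-1\quad(r\le i<q).$$
Let
$$\mathfrak b=(y,z)^{r-1}\subset S,\qquad Q=\mathfrak b/\mathfrak m^e\mathfrak b .$$
Since $F\in\mathfrak m^e$, $Q$ is an $O$-module. It is generated by $v_i=y^{r-1-i}z^i$ for $0\le i<r$.

Send $g_i$ to $v_i$ for $i<r$, and send the other $h$ generators of $J$ to a basis of $k^h$. This respects the relations (8):

* For $i<r-1$, the relation becomes $zv_i=yv_{i+1}$.
* For $i=r-1$, both sides vanish, because $c_r-c_{r-1}=e$ and $z^eQ=0$.
* For $i\ge r$, both sides vanish in $k^h$.

We obtain a surjection
$$\rho\colon J\to Q\oplus k^h .$$

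The submodule $V=\mathfrak m^{e-1}Q$ is killed by $\mathfrak m$. It has as a basis the monomials $x^ay^bz^c$ of degree $r+e-2$ with $b+c\ge r-1$. Hence
$$s:=\dim V=\sum_{t=0}^{e-1}(r+t)>er .$$

For each subspace $W\subset V$ of dimension $\lfloor s/2\rfloor$, let $I_W\subset S$ be the preimage of the ideal $\rho^{-1}(W\oplus0)\subset O$. These ideals are $\mathfrak m$-primary and contain $F$. They are pairwise distinct and have the same colength $n_0$. The tautological subbundle makes them a flat family, so we obtain an injective morphism
$$\operatorname{Gr}(\lfloor s/2\rfloor,V)\to H_{n_0}.$$

**Some member is not smoothable.** Since $e\ge8$, the Grassmannian has dimension
$$\Big\lfloor \frac{s^2}4\Big\rfloor\ \ge\ \frac{e^2r^2}{4}\ =\ \frac{49}{4}e^2h^2\ \ge\ 98\,eh^2 .$$
On the other hand, $\dim Q\le r\dim S/\mathfrak m^e\le7he^3$, so
$$
n_0=e\left(\binom{8h}{2}+(e-1)h\right)+h+\dim Q/W\ \le\ 32\,eh^2+8e^3h .
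$$
Since $h=6e^2(f-1)^2\nu>12e^2$, this gives
$$3n_0\ \le\ 96\,eh^2+24e^3h\ <\ 98\,eh^2. \tag{9}$$
The family therefore has dimension greater than $\dim H_{n_0}^{\rm sm}$. Choose $W$ such that $I_W$ is not smoothable.

**This member is a non-reduced point.** The module $M=Q/W$ is killed by $\mathfrak m^e$. By Proposition 4, $M\oplus k^h$ lifts to an $R$-flat module over some $R[x,y,z]/(F+\tau x)$ with $\tau^{\kappa\nu}\ne0$. Apply Lemma 5 to the surjection $J\to M\oplus k^h$ induced by $\rho$. This gives a flat deformation of $S/I_W$ whose ideal contains $F+\tau x$. By Proposition 2, the local ring $\mathcal O$ of $H_{n_0}$ at $[I_W]$ contains a nilpotent $g$ with $g^\nu\ne0$.

**All large $n$.** We have $e\le9$ and $h\le6\cdot81\cdot64\,\nu=31104\,\nu$. So (9) gives
$$n_0<294\cdot31104^2\,\nu^2<3\cdot10^{11}\nu^2 .$$
For $n>n_0$, add $n-n_0$ distinct reduced points away from the origin. The completed local ring of $H_n$ at the resulting point is a power series ring over $\widehat{\mathcal O}$. Lemma 1 now gives the second statement of the Theorem.

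**Arbitrary fields.** Take $\nu=1$. The Hilbert scheme commutes with extension of the ground field. Prime fields are perfect, so non-reducedness over the algebraic closure of a prime field implies non-reducedness over the prime field itself. It then persists over every extension field. ∎

## 8. Proof of the Corollary

Let $Z=V(I_W)$ be the non-reduced point of $H_{n_0}$ found above, with $\nu=1$.

**(1)** For $\dim X\le2$ the Hilbert schemes are smooth [Fo]. Let $d=\dim X\ge3$. In $\operatorname{Hilb}^{n_0}(\mathbb A^d)$, consider the open set of subschemes that are embedded by the projection $\mathbb A^d\to\mathbb A^3$. Projection retracts this open set onto $H_{n_0}$. So $\mathcal O_{H_{n_0},[Z]}$ injects into the local ring of $\operatorname{Hilb}^{n_0}(\mathbb A^d)$ at $[Z]$, which is therefore non-reduced.

The completed local ring of a Hilbert scheme at a finite subscheme depends only on its embedding in the formal neighbourhood of its support. Since $X$ is smooth of dimension $d$, the result transfers to $X$.

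**(2)** Let $C_n$ be the scheme of commuting triples of $n\times n$ matrices. The open subscheme of $C_n\times\mathbb A^n$ on which the vector is cyclic is a $\mathrm{GL}_n$-torsor over $H_n$. If $C_n$ were reduced, $H_n$ would be reduced too.

**(3)** Let $d\ge n_0$ and $n=\binom{d+2}3$. The border basis scheme of $\mathfrak m^d$ is the open subscheme $\mathcal B\subset H_n$ on which the monomials of degree less than $d$ form a basis of the quotient. In a degree-compatible order these monomials precede all others, so $\mathcal B$ is also the Gröbner stratum of $\mathfrak m^d$.

The map $S_{<d}\to\mathcal O_Z$ is surjective because $\mathfrak m^{n_0}\subset I_W$. If its kernel contains a nonzero polynomial, add to $Z$ a reduced point at which that polynomial does not vanish. The map stays surjective. Repeating this, we reach a point $[Z']\in\mathcal B$, where $Z'$ is the disjoint union of $Z$ and reduced points. So $\mathcal B$ is non-reduced at $[Z']$.

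The ideal of $Z'$ contains each monomial of degree $d$, up to terms of lower degree. Scaling $Z'$ towards the origin therefore has limit $V(\mathfrak m^d)$. The non-reduced locus of $H_n$ is closed and invariant under scaling, so it contains $[\mathfrak m^d]$. ∎

**What is not proved here.** I have not optimized the bound on $n$. The argument does not decide whether $H_n$ has a generically non-reduced component or only embedded components. Part (3) of the Corollary makes no claim about purely lexicographic strata.
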